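\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}

\title{Mean-field dynamos and H\"older flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct time-periodic incompressible flows on $\T^3$, H\"older continuous with every exponent below $1$, for which the propagator of the magnetic induction equation converges in operator norm as the resistivity tends to zero. The limit can be made arbitrarily close to the propagator of any given mean-field dynamo, with an $\alpha$-effect and a turbulent resistivity. To our knowledge, this is the first derivation of mean-field electrodynamics at infinite magnetic Reynolds number for one deterministic flow and all initial fields. It follows from an h-principle that determines the closure of the set of all such limits.
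\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the kinematic induction equation
\begin{equation}\label{e:ind}
\partial_tB=\curl(u\times B)+\kappa\Delta B,\qquad \dv B=0,\qquad B|_{t=0}=B_{in},
\end{equation}
on $\T^3=(\R/2\pi\Z)^3$. The magnetic field $B$ is carried and stretched by a prescribed divergence-free velocity $u$, and $\kappa>0$ is the resistivity. Let $H$ be the space of real, divergence-free, mean-zero $L^2$ fields, and let $S_\kappa(t)$ be the propagator $B_{in}\mapsto B(t)$ on $H$. If $u$ is Lipschitz, the energy balance
\[
\frac12\frac{d}{dt}\|B\|_{L^2}^2=\int_{\T^3}(B\cdot\nabla u)\cdot B\,dx-\kappa\|\nabla B\|_{L^2}^2
\]
gives bounds uniform in $\kappa$, and as $\kappa\to0$ the field becomes frozen into the fluid. For a turbulent velocity one expects instead that the large scales of $B$ obey the \emph{mean-field equation}
\begin{equation}\label{e:mf}
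\partial_tB=\alpha\curl B+\beta\Delta B,
\end{equation}
with coefficients that are set by the flow and do not vanish with $\kappa$. We ask whether there is any fixed flow for which this is the true behaviour of \eqref{e:ind} as $\kappa\to0$. The answer is yes, up to an error that can be prescribed.

\begin{theorem}\label{t:main}
Let $\alpha\in\R$, $\beta>0$ and $\eps>0$. There is a divergence-free field $u$, $1$-periodic in time and of class $C^\infty(\R;C^\gamma(\T^3))$ for every $\gamma<1$, with the following properties. As $\kappa\to0$, the operators $S_\kappa(t)$ converge to a limit $S_0(t)$ in $\LL(H,H^{-2})$, uniformly in $t\in[0,1]$, and $S_\kappa(1)\to S_0(1)$ in $\LL(H,H^s)$ for every $s$. The limit satisfies
\begin{equation}\label{e:close}
\sup_{0\le t\le1}\big\|S_0(t)-e^{t(\alpha\curl+\beta\Delta)}\big\|_{\LL(H,H^{-2})}
+\big\|S_0(1)-e^{\alpha\curl+\beta\Delta}\big\|_{\LL(H)}\le\eps.
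\end{equation}
Moreover, the growth rate $\Gamma(\kappa)=\lim_{n\to\infty}\frac1n\log\|S_\kappa(n)\|_{\LL(H)}$ has a limit as $\kappa\to0$, which lies within $\eps$ of $\max_{k\in\Z^3\setminus\{0\}}(|\alpha||k|-\beta|k|^2)$.
\end{theorem}

The flow depends neither on $\kappa$ nor on $B_{in}$. No subsequence and no ensemble average is taken. The theorem is a special case of Theorem \ref{t:general}, two aspects of which we describe first.

\subsection{h-principle}
The mean-field propagator in \eqref{e:close} can be replaced by \emph{any} continuous path $\Phi(t)$ of compact operators $H\to H^{-2}$ such that $\Phi(0)=I$ and $\Phi(1)$ is compact on $H$. These conditions are also necessary. In particular:
\begin{itemize}
\item {\bf Mean-field models.} One may take the propagator of $\partial_tB=\curl(U\times B+\alpha B)+\beta\Delta B$, with any smooth $U(x,t)$ and any smooth tensor $\alpha(x,t)$. This covers the $\alpha^2$ and $\alpha\Omega$ dynamos.
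\item {\bf Density.} The operators $S_0(1)$ are dense in the compact operators on $H$. Hence no nonconstant continuous functional on $H$, magnetic helicity included, is conserved by all zero-resistivity limits.
\end{itemize}

\subsection{Fast dynamo action and sharpness}
If $|\alpha|>\beta$ and $\eps$ is small, the flow of Theorem \ref{t:main} is a fast dynamo: $\Gamma(\kappa)$ stays positive as $\kappa\to0$. Its growing Floquet modes satisfy $\|B\|_{H^s}\le C_s\|B\|_{L^2}$ at integer times, uniformly in $\kappa\le1$. Their number stays bounded as $\kappa\to0$. Thus no small-scale dynamo competes with the mean-field modes. Taking $\alpha=0$ and a general periodic $U$, we also see that every dynamo operating at one resistivity has a fast counterpart with nearly the same period map.

The H\"older exponent cannot be raised to $1$. For Lipschitz $u$ the weak limit of $S_\kappa(1)$ is the push-forward by the flow map, which is invertible and so is not a norm limit of compact operators. Nor can one take $\eps=0$ in \eqref{e:close}. Indeed, put $\phi=\|u\|_\infty\operatorname{dist}(\cdot,\operatorname{supp}B_{in})$. Testing \eqref{e:ind} with $e^{2\phi/\kappa}B$ gives
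\[
\|e^{\phi/\kappa}B(t)\|_{L^2}\le e^{C\|u\|_\infty^2t/\kappa}\|B_{in}\|_{L^2}.
\]
So $S_0$ has finite speed of propagation, whereas solutions of \eqref{e:mf} are analytic for $t>0$.

\subsection{Turbulence}
Equation \eqref{e:mf} goes back to Parker \cite{Pa} and to Steenbeck, Krause and R\"adler, see \cite{KR}. It underlies most models of solar and galactic magnetism. Its usual derivations need a small magnetic Reynolds number or a short correlation time, and its status as $\kappa\to0$ has long been disputed. Moffatt \cite{Mo} pointed out that the formulas for $\alpha$ and $\beta$ in a perfect conductor need not converge. Computations show that $\alpha$ depends on the magnetic Reynolds number in a complicated way \cite{CHT}. Cattaneo and Hughes \cite{CH} argue that at small $\kappa$ the growth of fluctuations can deprive the mean-field coefficients of their meaning. The failure of flux freezing in rough flows is discussed by Eyink \cite{Ey}.

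Theorem \ref{t:main} shows that these obstacles can be absent. Our flows are designed for the purpose, and we make no claim about physical turbulence. They solve the Euler equations only with a force, which has the same regularity as $u$. We do not bound the magnetic energy uniformly in $\kappa$ at non-integer times.

\subsection{Dynamos and anomalous dissipation in PDEs}
At fixed resistivity, the $\alpha$-effect of small-scale periodic flows is classical \cite{Ro}. Butori and Luongo \cite{BL} derive mean-field equations as scaling limits of stochastic induction equations, where the noise changes along the limit.

For a fixed flow and $\kappa\to0$, recent work has concentrated on the fast dynamo problem. Rowan gave a subsequential example \cite{Row1} and a smooth random one \cite{Row2}, and Niebel \cite{Ni} a steady Lipschitz one. Coti Zelati, Sorella and Villringer constructed a time-periodic Lipschitz fast dynamo \cite{CZSV1}, and then smooth steady ones \cite{CZSV2}. All these flows are at least Lipschitz, so their limits obey flux freezing. In \cite{CZSV1,CZSV2} the limiting eigenmodes are distributions, as anticipated in \cite{MP}.

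The result closest to ours is the h-principle of Del Nin, Faraco, Lindberg and Mengual \cite{DFLM}. Given one smooth field $\bar B$, they use convex integration to find a velocity in $L^1_tW^{1,p}$ and particular weak solutions of \eqref{e:ind} that are close to $\bar B$ in a time-averaged sense. In their class uniqueness is not available. Here $u$ is bounded, solutions are unique, and the whole propagator is prescribed.

For passive scalars, anomalous dissipation by a fixed deterministic flow was first proved in \cite{DEIJ}. Armstrong and Vicol \cite{AV} obtained it for all $H^1$ data by iterated homogenization. Burczak, Sz\'ekelyhidi and Wu carried that method over to weak Euler flows \cite{BSW1} and proved optimal scalar regularity \cite{BSW2}. Hess-Childs and Rowan \cite{HCR} built a H\"older flow that dissipates every mean-zero scalar completely.

\subsubsection{Iterated homogenization and our result}
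As in \cite{AV,BSW1}, we argue by induction from small scales to large ones, and we use unidirectional oscillations, for which the cell problem is explicit. Alternating bursts of motion with pauses that damp the high modes is an old device of Backus \cite{Ba}. The magnetic problem raises three further issues.
\begin{itemize}
\item The propagator is not a contraction, so an error made at one scale is amplified by all larger scales. We therefore do not compare each scale with a heat equation. We compare it with an explicit Fourier multiplier, and the error is then superpolynomially small.
\item Stretching could destabilize this multiplier. For a sine shear, however, the constraint $\dv B=0$ forces it to be a scalar of modulus at most $1$, for every $\kappa$.
\item Resistivity can be strong enough to smear out a shear and still too weak to damp the preceding scale. We exclude this regime by making the shears much shorter than the pauses.
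\end{itemize}
The remaining ingredient is a controllability statement for the ideal equation. It uses loops of the kind introduced by Parker \cite{Pa}, and a Lie bracket argument familiar from geometric control \cite{AS}. Coupling of Fourier modes by the velocity is also used in \cite{Row1}.

\subsection{Notation}
We let $H^s$ be the Sobolev scale over $H=H^0$, with squared norm $\sum_{k\neq0}|k|^{2s}|\hat B(k)|^2$. The norm of $\LL(H^s,H^{s'})$ is $\|\cdot\|_{s\to s'}$, and $\|\cdot\|=\|\cdot\|_{0\to0}$. An operator is \emph{smoothing} if it lies in $\LL(H,H^s)$ for all $s$. It has \emph{finite order} if, for some $r$, it lies in $\LL(H^{s+r},H^s)$ for all $s$.

We write $m(D)$ for the multiplier with symbol $m(k)$, and $\Pi_{<\lambda}$ for the projection on $|k|<\lambda$. We put $G_\sigma=e^{\sigma\Delta}$, so that $\|G_\sigma-I\|_{0\to-2}\le\sigma$. The plane $V_k=\{b\in\C^3:b\cdot k=0\}$ is identified with the fields $be^{\ii k\cdot x}$. Also $(a\otimes b)c=(b\cdot c)a$, and $J_0$ is the Bessel function. All velocities are divergence-free. The \emph{ideal} propagator of a smooth velocity is the one with $\kappa=0$.

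\subsection{Paper outline}
Section \ref{s:blocks} states three propositions, from which Section \ref{s:main} deduces the theorems. Section \ref{s:pulse} contains the estimates for shears. The three propositions are proved in Sections \ref{s:filter}, \ref{s:heat} and \ref{s:ideal}.

\section{Building blocks for the proof of Theorem \ref{t:main}}\label{s:blocks}

Let $\X$ be the Banach space of continuous paths $\Phi$ from $[0,1]$ to the compact operators $H\to H^{-2}$ such that $\Phi(1)$ is compact on $H$, with the norm
\[
\|\Phi\|_\X=\sup_t\|\Phi(t)\|_{0\to-2}+\|\Phi(1)\|.
\]
We use the same norm on other time intervals. The following standard facts come from energy estimates and Duhamel's formula.
\begin{enumerate}[(F1)]
\item If $u$ is bounded and $\kappa>0$, then \eqref{e:ind} has a unique solution in $C_tH\cap L^2_tH^1$, and $S_\kappa\in\X$. For fixed $\kappa$, the operator $S_\kappa(t)\in\LL(H)$ depends continuously on $u\in L^\infty$, uniformly in $t$.
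\item If $u$ is smooth, then $S_\kappa(t)$ is bounded on each $H^s$, $s\in\R$, uniformly in $\kappa,t\in[0,1]$. Moreover $\|S_\kappa(t)-S_0(t)\|_{2\to0}\le C\kappa$.
\item The propagator of $c\,u(ct,x)$ at resistivity $\kappa$ is $S_{\kappa/c}(ct)$. So rescaling time does not affect limits as $\kappa\to0$.
\end{enumerate}

\subsection{Construction of the vector field -- Filters}
Set
\begin{equation}\label{e:par}
\lambda_q=2^{q^2},\qquad\tau_q=(q!)^{-5},\qquad\eps_q=2^{-q^3},\qquad\Pi_q=\Pi_{<\lambda_q/2}.
\end{equation}
The core of the paper is a flow that removes the frequencies above $\lambda_q/2$ and barely moves the low ones, however small $\kappa$ is.

\begin{proposition}\label{p:filter}
For every large $q$ there is a velocity $w_q$, supported in $0\le t\le\tau_q$ and of class $C^\infty(\R;C^\gamma)$ for all $\gamma<1$, whose propagator $F^\kappa_q(t)$ has the following properties. Write $F_q^\kappa=F^\kappa_q(\tau_q)$.
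\begin{enumerate}[(i)]
\item $\sup_{\kappa>0}\|F_q^\kappa\|_{0\to s}<\infty$ for every $s$.
\item As $\kappa\to0$, the path $F_q^\kappa(\cdot)$ converges in $\X$ to a path $F_q^0(\cdot)$.
\item $\|F^0_q-\Pi_qm_q(D)\|\le\eps_q$, where $m_q$ is a scalar symbol with $|m_q|\le1$, and $m_q(k)\to1$ as $q\to\infty$ for each $k$.
\item $\sup_t\|F_q^0(t)-I\|_{0\to-2}\le C4^q\lambda_q^{-2}$, with an absolute constant $C$.
\end{enumerate}
\end{proposition}

A \emph{filter} is a time-rescaled copy of some $w_q$. A velocity on $[0,1]$ is \emph{filtered} if it is a finite concatenation of filters and of smooth fields that vanish near the ends of their time intervals, and if the first piece is a filter.

\begin{lemma}\label{l:filtered}
For a filtered velocity, $S_\kappa$ converges in $\X$ as $\kappa\to0$, and $S_\kappa(1)$ converges in $\LL(H,H^s)$ for every $s$. The limit $S_0$ is the concatenation of the limits of the pieces.
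\end{lemma}

\begin{proof}
Let $Y^\kappa$ be the propagator from time $0$ to the end of one of the pieces. By Proposition \ref{p:filter}(i),(ii), (F2), (F3) and induction over the pieces, $Y^\kappa$ is bounded in every $\LL(H,H^s)$ for $\kappa\le1$ and converges in $\LL(H)$. By interpolation it converges in every $\LL(H,H^s)$. Uniform convergence inside the next piece follows from (ii) if that piece is a filter, and from (F2) if it is smooth.
\end{proof}

\subsection{Turbulent resistivity}
Filters allow us to produce the term $\beta\Delta B$.

\begin{proposition}\label{p:heat}
For all $\sigma,\eta>0$ there is a filtered velocity whose limit $S_0$ is within $\eta$ of the path $t\mapsto G_{\sigma t}$ in $\X$.
\end{proposition}

\subsection{Construction of the vector field -- The ideal h-principle}
The last block involves only smooth flows and $\kappa=0$. It gives closeness in a weak norm and on smooth data only.

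\begin{proposition}\label{p:ideal}
Let $\Phi\in\X$ with $\Phi(0)=I$, let $K$ be smoothing, and let $\eta>0$. There is a smooth velocity, vanishing near $t=0$ and $t=1$, whose ideal propagator $T$ satisfies
\[
\sup_t\|(T(t)-\Phi(t))K\|_{0\to-2}\le\eta .
\]
\end{proposition}

\section{Proofs of the main results}\label{s:main}

\begin{theorem}\label{t:general}
Let $\Phi\in\X$ with $\Phi(0)=I$, and let $\eps>0$. There is a divergence-free field $u$, $1$-periodic in time and of class $C^\infty(\R;C^\gamma(\T^3))$ for all $\gamma<1$, such that as $\kappa\to0$
\[
S_\kappa\to S_0\ \text{ in }\X,\qquad S_\kappa(1)\to S_0(1)\ \text{ in }\LL(H,H^s)\text{ for all }s,
\]
and $\|S_0-\Phi\|_\X\le\eps$.
\end{theorem}

By (F1), every limit in $\X$ of propagators of a bounded velocity starts at $I$. So the closure of the set of these limits is exactly $\{\Phi\in\X:\Phi(0)=I\}$.

\begin{proof}[Proof of Theorem \ref{t:main}]
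The path $\Phi(t)=e^{t(\alpha\curl+\beta\Delta)}$ lies in $\X$, and its generator has the eigenvalues $\pm\alpha|k|-\beta|k|^2$. The number $\Gamma(\kappa)$ is the logarithm of the spectral radius of $S_\kappa(1)$. The spectral radius is continuous on compact operators \cite[Ch.~IV, \S3]{Ka}. It remains to apply Theorem \ref{t:general} with a small enough error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
\emph{Step 1. Choice of parameters.} After an arbitrarily small change of $\Phi$ in $\X$, we may assume that $\Phi$ is constant on $[0,\delta]$ and on $[1-\delta,1]$ for some $\delta>0$. The values of $\Phi$ form a compact set of compact operators, and the self-adjoint operators $G_\sigma$ tend strongly to $I$. So we can fix $\sigma>0$ with
\begin{equation}\label{e:sigma}
\sigma(1+\|\Phi(1)\|)+\sup_t\|\Phi(t)(G_\sigma-I)\|_{0\to-2}+\|G_\sigma\Phi(1)G_\sigma-\Phi(1)\|\le\eps/4 .
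\end{equation}

\emph{Step 2. The smooth part.} Apply Proposition \ref{p:ideal} on $[\delta,1-\delta]$, with $K=G_\sigma$ and with $\eta$ such that $\eta(1+\|G_\sigma\|_{-2\to0})\le\eps/4$. Let $v$ be the resulting velocity and $T$ its ideal propagator. Define
\[
\Psi(t)=\begin{cases}
G_{\sigma t/\delta},&0\le t\le\delta,\\
T(t)G_\sigma,&\delta\le t\le1-\delta,\\
G_{\sigma(t-1+\delta)/\delta}\,T(1-\delta)G_\sigma,&1-\delta\le t\le1.
\end{cases}
\]
The heat semigroup contracts $H^{-2}$. Therefore
\begin{align*}
\sup_t\|\Psi(t)-\Phi(t)\|_{0\to-2}&\le\eta+\sup_t\|\Phi(t)(G_\sigma-I)\|_{0\to-2}+\sigma(1+\|\Phi(1)\|),\\
\|\Psi(1)-\Phi(1)\|&\le\eta\|G_\sigma\|_{-2\to0}+\|G_\sigma\Phi(1)G_\sigma-\Phi(1)\|.
\end{align*}
By \eqref{e:sigma}, $\|\Psi-\Phi\|_\X\le\eps/2$.

\emph{Step 3. The rough part.} Take the velocity of Proposition \ref{p:heat} with error $\eta'\le 1$. Run it, rescaled, on $[0,\delta]$ and again on $[1-\delta,1]$, and run $v$ in between. The result $u$ is filtered. Its periodic extension has the required regularity, and Lemma \ref{l:filtered} gives the convergence. Since $T(t)$ is bounded on $H$, we have $\|S_0-\Psi\|_\X\le C_v\eta'$. Choose $\eta'$ so that this is at most $\eps/2$.
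\end{proof}

\section{Estimates for shear pulses}\label{s:pulse}

Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. The \emph{pulse} of direction $j\in\Z/3\Z$, amplitude $a>0$, frequency $\lambda\in\N$ and duration $h$ is the velocity
\[
u(t,x)=\frac ah\,\chi\Big(\frac th\Big)\sin(\lambda x_{j+1})\,e_j,\qquad0\le t\le h.
\]
Let $P(t)$ be its propagator, for some $\kappa\ge0$. In this section $\Pi=\Pi_{<\lambda/2}$.

\begin{lemma}\label{l:pulse}
There are a scalar symbol $p(t,k)$ and an absolute constant $\vartheta<1$ such that:
\begin{enumerate}[(i)]
\item $\|P(t)\|\le1+a\lambda$ and $\Pi P(t)\Pi=\Pi\,p(t,D)$.
\item $|p|\le1$ and $|1-p(t,k)|\le(\kappa t+a^2)|k|^2$. The symbol is continuous in $\kappa\ge0$, and for $\kappa=0$ it equals $J_0\big(ak_j\int_0^{t/h}\chi\big)$.
\item If $\kappa\lambda^2h\le1$ and $a|k_j|\ge\frac14$, then $|p(h,k)|\le\vartheta$.
\end{enumerate}
\end{lemma}

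\begin{proof}
The components $B_{j+1}$ and $B_{j+2}$ solve the scalar equation $\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta$. The component $B_j$ solves it with the source $B_{j+1}\partial_{j+1}u_j$. The scalar equation contracts $L^2$, so $\|P(t)\|\le1+a\lambda$.

The operator $P(t)$ couples $k$ only to $k+\lambda\Z e_{j+1}$, so $\Pi P(t)\Pi$ is a multiplier. Let $p(t,k)$ be the $k$-th Fourier coefficient of the scalar solution with datum $e^{\ii k\cdot x}$. For $b\in V_k$, the $k$-th coefficient of $P(t)(be^{\ii k\cdot x})$ is $p\,b+c\,e_j$, where $c$ comes from the source. The solution is divergence-free, so $ck_j=0$. If $k_j=0$, then $B_{j+1}=b_{j+1}e^{\ii k\cdot x-\kappa t|k|^2}$ and the advection term vanishes. The source then affects only the frequencies $k\pm\lambda e_{j+1}$. In both cases $c=0$, which proves (i).

Let $W$ be a standard Brownian motion in $\R^3$, and put
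\[
\zeta=\int_0^t\frac ah\,\chi\Big(\frac{t-r}h\Big)e^{\ii\lambda\sqrt{2\kappa}\,W^{j+1}_r}\,dr,\qquad|\zeta|\le a .
\]
The backward stochastic characteristic from $x$ ends at $x+\sqrt{2\kappa}\,W_t-e_j\operatorname{Im}(e^{\ii\lambda x_{j+1}}\zeta)$. We insert this in the Feynman--Kac formula and average over $x$, which gives
\[
p(t,k)=\E\big[e^{\ii\sqrt{2\kappa}\,k\cdot W_t}J_0(k_j|\zeta|)\big].
\]
Since $|J_0|\le1$ and $|1-J_0(y)|\le y^2/4$, we obtain (ii).

If $\kappa\lambda^2h\le1$ and $t=h$, then $\E|\zeta|\ge\E\operatorname{Re}\zeta\ge a/e$. Hence $|\zeta|\ge a/4$ with probability at least $\frac1e-\frac14>\frac1{10}$. This gives (iii) with $\vartheta=1-\frac1{10}\big(1-\sup_{|y|\ge1/16}|J_0(y)|\big)$.
\end{proof}

The next lemma shows that, between approximate low-pass filters, the large norms of the pulses do not accumulate.

\begin{lemma}\label{l:product}
Let $P_1,\dots,P_N$ be propagators of pulses of frequency $\lambda$, possibly stopped early, with symbols $p_l$ and norms at most $M$, where $M\ge1$. Let $\|A_l-\Pi\mu_l(D)\|\le\eta$ for $0\le l\le N$, with scalar symbols $|\mu_l|\le1$. If $(N+1)M^2\eta\le1$, then
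\[
\big\|A_NP_N\cdots A_1P_1A_0-\Pi\mu(D)\big\|\le2(N+1)M^2\eta,\qquad\mu=\prod_l\mu_l\prod_lp_l .
\]
\end{lemma}

\begin{proof}
Write $A_l=\Pi\mu_l(D)+E_l$ and expand the product. By Lemma \ref{l:pulse}(i), a pulse standing between two copies of $\Pi$ can be replaced by the contraction $p_l(D)$. So the term with no $E_l$ equals $\Pi\mu(D)$. In a term with $r$ factors $E_l$, at most $2r$ pulses are adjacent to such a factor, so its norm is at most $(M^2\eta)^r$. These terms sum to at most $(1+M^2\eta)^{N+1}-1\le2(N+1)M^2\eta$.
\end{proof}

\section{Iterated homogenization -- Proof of Proposition \ref{p:filter}}\label{s:filter}

\emph{Step 1. The flow.} In addition to \eqref{e:par}, set
\[
N_q=3q^4,\qquad h_q=\tau_{q+1}\frac{\lambda_q^2}{\lambda_{q+1}^2},\qquad M_q=1+\frac{\lambda_{q+1}}{\lambda_q}\le4^{q+1}.
\]
We consider only indices $q\ge q_0$, where $q_0$ is so large that for all of them
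\begin{equation}\label{e:large}
(2N_q+1)\tau_{q+1}\le\frac{\tau_q}2,\qquad4(N_q+1)M_q^2\eps_{q+1}\le\eps_q,\qquad\vartheta^{q^4}+e^{-q^5/8}\le\frac{\eps_q}2 .
\end{equation}

A \emph{$q$-block} is a time interval of length $\tau_q$, subdivided as follows. It begins with $N_q+1$ consecutive $(q+1)$-blocks, separated by $N_q$ pulses. These pulses have amplitude $\lambda_q^{-1}$, frequency $\lambda_{q+1}$ and duration $h_q$, and their directions run cyclically through $1,2,3$. The block ends with a \emph{pause}, during which the velocity is zero. By \eqref{e:large}, the pause lasts at least $\tau_q/2$. We say that these pulses and this pause are of generation $q$.

Let $w_q$ be the sum of all pulses, of all generations $r\ge q$, in the $q$-block $[0,\tau_q]$. Their time intervals have disjoint interiors. For fixed $n$ and $\gamma<1$, the pulses of generation $r$ together have $C^n_tC^\gamma_x$ norm at most
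\[
C_n\lambda_r^{-1}h_r^{-n-1}\lambda_{r+1}^\gamma=\lambda_r^{\gamma-1+o(1)}\qquad(r\to\infty).
\]
This is summable in $r$, so $w_q$ has the stated regularity.

\emph{Step 2. The effective multiplier.} Let $m_q^\kappa(t,k)$ be the product of $e^{-\kappa t^*|k|^2}$ and the symbols of all pulses begun before time $t$. Here $t^*$ is the measure of the part of $[0,t]$ not covered by pulses, and a pulse in progress is stopped at time $t$. There are at most $\tau_q/\tau_{r+1}$ pulses of generation $r$. So the squares of all the amplitudes sum to at most $Cq^5\lambda_q^{-2}$. By Lemma \ref{l:pulse}(ii), the product converges, and
\begin{equation}\label{e:low}
|m_q^\kappa|\le1,\qquad|1-m_q^\kappa(t,k)|\le(\kappa\tau_q+Cq^5\lambda_q^{-2})|k|^2 .
\end{equation}
By dominated convergence, $m_q^\kappa(\tau_q,k)$ tends to $m_q(k):=m_q^0(\tau_q,k)$ as $\kappa\to0$.

We claim that, for every $\kappa>0$,
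\begin{equation}\label{e:high}
|m_q^\kappa(\tau_q,k)|\le\eps_q/2\qquad\text{if }|k|\ge\lambda_q/2 .
\end{equation}
Suppose first that $\kappa\lambda_q^2\tau_{q+1}\le1$, that is, $\kappa\lambda_{q+1}^2h_q\le1$. Some component of $k$ satisfies $|k_j|\ge\lambda_q/4$. By Lemma \ref{l:pulse}(iii), the $q^4$ pulses of generation $q$ and direction $j$ contribute a factor at most $\vartheta^{q^4}$. In the opposite case $\kappa\lambda_q^2\tau_q>q^5$, and the final pause contributes a factor at most $e^{-q^5/8}$. All other factors have modulus at most $1$, so \eqref{e:high} follows from \eqref{e:large}.

\emph{Step 3. Induction from small scales to large.} We show that, for all $\kappa>0$ and $t\in[0,\tau_q]$,
\begin{align}
\big\|\Pi_q\big(F_q^\kappa(t)-m_q^\kappa(t,D)\big)\big\|&\le\eps_q,\label{e:A}\\
\big\|F_q^\kappa-\Pi_qm_q^\kappa(\tau_q,D)\big\|&\le\eps_q.\label{e:B}
\end{align}
Fix $\kappa$, and first replace all pulses of generation at least $Q$ by zero, both in the flows and in the symbols. Then $F^\kappa_Q(t)=G_{\kappa t}$, so \eqref{e:A} is trivial for $q=Q$. The bound \eqref{e:B} holds for $q=Q$ if $Q$ is large, because $\tau_Q\lambda_Q^2/Q^3\to\infty$. The proof of \eqref{e:high} remains valid for $q<Q$.

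Assume \eqref{e:A} and \eqref{e:B} for $q+1$. With $N=N_q$ and $\rho$ the length of the pause,
\begin{equation}\label{e:factor}
F_q^\kappa=G_{\kappa\rho}\,F^\kappa_{q+1}P_NF^\kappa_{q+1}\cdots P_1F^\kappa_{q+1}.
\end{equation}
Lemma \ref{l:product}, with $\lambda=\lambda_{q+1}$, $M=M_q$ and $\eta=\eps_{q+1}$, together with \eqref{e:large}, gives
\[
\big\|F_q^\kappa-\Pi_{q+1}m_q^\kappa(\tau_q,D)\big\|\le\eps_q/2 .
\]
Now \eqref{e:high} yields \eqref{e:B}.

For \eqref{e:A}, note that $\Pi_{q+1}F_q^\kappa(t)$ is a product of the same kind, with at most $N_q$ pulses. Its leftmost factor $A_l$ is one of the following:
\begin{itemize}
\item $\Pi_{q+1}F^\kappa_{q+1}(t')$, if $t$ lies in a $(q+1)$-block;
\item $\Pi_{q+1}$, if $t$ lies in a pulse of generation $q$;
\item $\Pi_{q+1}G_{\kappa t'}F^\kappa_{q+1}$, if $t$ lies in the final pause.
\end{itemize}
Here $t'$ is the time elapsed in the current piece. In each case the inductive hypothesis allows us to apply Lemma \ref{l:product}, and \eqref{e:A} follows.

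Finally, let $Q\to\infty$. The truncated flows converge uniformly, so their propagators converge in norm by (F1). The symbols converge for each $k$, and $\Pi_q$ has finite rank. Thus \eqref{e:A} and \eqref{e:B} hold for $w_q$ itself.

\emph{Step 4. Uniform bounds.} By Lemma \ref{l:product}, a string of consecutive factors in \eqref{e:factor} has norm at most $2$ if it begins and ends with $F^\kappa_{q+1}$. It has norm at most $2M_q$ if there is one more pulse, complete or not, at one of its ends. For $r\ge q$ put
\[
\Lambda_{q,r}=\prod_{q\le j<r}2M_j\le4^{r-q}\lambda_r/\lambda_q .
\]
Descending through the nested blocks that contain $t$, we find
\begin{equation}\label{e:descend}
F_q^\kappa(t)=F_r^\kappa(t')\,Y^\kappa(t)\quad\text{or}\quad F_q^\kappa(t)=Y^\kappa(t),\qquad\|Y^\kappa(t)\|\le\Lambda_{q,r}.
\end{equation}
The first case occurs if $t$ lies in an $r$-block, and the second if it lies in a pulse or pause of generation below $r$. The operator $Y^\kappa(t)$ is a product of a number of factors that is bounded in terms of $r$. Each factor is a complete block, or else a pulse or pause acting immediately after a complete block.

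In the same way, iterating \eqref{e:factor} gives $F_q^\kappa=GF_r^\kappa Y$, where $G$ is a heat operator and $\|Y\|\le\Lambda_{q,r}$. By \eqref{e:B}, $\|(I-\Pi_r)F_q^\kappa\|\le\eps_r\Lambda_{q,r}$. For $s\ge0$ we conclude that
\[
\|F_q^\kappa\|_{0\to s}\le2\lambda_q^s+\sum_{r\ge q}\lambda_{r+1}^s\eps_r\Lambda_{q,r}<\infty .
\]
This proves (i).

Next, \eqref{e:A} and \eqref{e:descend} give $\|\Pi_rF_q^\kappa(t)\|\le2\Lambda_{q,r}$, and hence
\[
\|(I-\Pi_q)F_q^\kappa(t)\|_{0\to-2}\le8\sum_{r>q}\lambda_{r-1}^{-2}\Lambda_{q,r}\le C4^q\lambda_q^{-2}.
\]
Combining this with \eqref{e:A} and \eqref{e:low}, we obtain
\begin{equation}\label{e:near}
\|F_q^\kappa(t)-I\|_{0\to-2}\le\kappa\tau_q+C4^q\lambda_q^{-2}.
\end{equation}

\emph{Step 5. The limit $\kappa\to0$.} Let $d_q=\limsup_{\kappa,\kappa'\to0}\|F_q^\kappa-F_q^{\kappa'}\|$. By \eqref{e:B} and the convergence of the symbols, $d_q\le2\eps_q$.

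Expand $F_q^\kappa-F_q^{\kappa'}$ as a telescoping sum over the factors of \eqref{e:factor}. When the difference falls on a pulse or on the pause, it acts immediately after a complete block. That term tends to zero by (i) and (F2). Each of the other $N_q+1$ terms is at most $(2M_q)^2\|F^\kappa_{q+1}-F^{\kappa'}_{q+1}\|$. Therefore $d_q\le4(N_q+1)M_q^2\,d_{q+1}$. Iterating up to the index $r$, we get
\[
d_q\le2^{Cr^2}d_r\le2^{Cr^2}\cdot2\eps_r\longrightarrow0\qquad(r\to\infty).
\]
So $F_q^\kappa$ converges in $\LL(H)$, for every $q$.

It follows, again by (i) and (F2), that for fixed $r$ the operator $Y^\kappa(t)$ in \eqref{e:descend} converges in $\LL(H)$, uniformly in $t$. By \eqref{e:near} at the index $r$,
\[
\limsup_{\kappa\to0}\ \sup_t\|F_q^\kappa(t)-Y^\kappa(t)\|_{0\to-2}\le C4^r\lambda_r^{-2}\Lambda_{q,r}\le C16^r\lambda_r^{-1}.
\]
Since $r$ is arbitrary, $F_q^\kappa(\cdot)$ is Cauchy in $\X$. This is (ii). Letting $\kappa\to0$ in \eqref{e:B}, \eqref{e:low} and \eqref{e:near} gives (iii) and (iv).\qed

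\section{Turbulent resistivity -- Proof of Proposition \ref{p:heat}}\label{s:heat}

Fix $n\in\N$, and put $a=2\sqrt{\sigma/n}$ and $N=3n$. Divide $[0,1]$ into $2N+1$ equal intervals. On the odd-numbered ones, run a rescaled copy of $w_q$. On the even-numbered ones, run pulses of amplitude $a$ and frequency $\lambda_q$, with directions running cyclically through $1,2,3$. This velocity is filtered. Let $S_0$ be its limit. Let $\mu(t,k)$ be the product of the $\kappa=0$ symbols of these $N$ pulses, each stopped at time $t$. It does not depend on $q$.

\emph{Step 1. The limit $q\to\infty$.} Let $Y_l=F_q^0P_l\cdots P_1F_q^0$ be the value of $S_0$ at the time $t_l$ when the $(l+1)$-st filter ends. Apply Lemma \ref{l:product} with $M=1+a\lambda_q$ and $\eta=\eps_q$, using Proposition \ref{p:filter}(iii). For large $q$ it gives
\begin{equation}\label{e:Yl}
\big\|Y_l-\Pi_q\,m_q(D)^{l+1}\mu(t_l,D)\big\|\le2(N+1)M^2\eps_q .
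\end{equation}
The symbol $\mu(1,k)=\prod_jJ_0(ak_j)^n$ vanishes at infinity, and $m_q\to1$ pointwise. Hence $S_0(1)=Y_N\to\mu(1,D)$ in $\LL(H)$.

During the next pulse, $S_0(t)=P_{l+1}(t')Y_l$. We have $M^3\eps_q\to0$ and
\[
\|(I-\Pi_q)P_{l+1}(t')\|_{0\to-2}\le4\lambda_q^{-2}M\to0 .
\]
So \eqref{e:Yl} and Lemma \ref{l:pulse}(i) show that $S_0(t)\to\mu(t,D)$ in $\LL(H,H^{-2})$, uniformly during the pulses. During a filter, $S_0(t)$ differs from its value at the start of that filter by at most $C4^q\lambda_q^{-2}M$ in $\LL(H,H^{-2})$, by Proposition \ref{p:filter}(iv). This also tends to zero. Thus $S_0\to\mu(\cdot,D)$ in $\X$.

\emph{Step 2. The limit $n\to\infty$.} By time $t$, the number of completed pulses in each direction is $nt+O(1)$. Since $J_0(y)=1-y^2/4+O(y^4)$, we have $\mu(t,k)\to e^{-\sigma t|k|^2}$ for each $k$, uniformly in $t$. As $|\mu|\le1$, this gives uniform convergence in $\LL(H,H^{-2})$.

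For some $c>0$ we also have $|J_0(y)|\le e^{-c\min(y^2,1)}$. Hence $|\mu(1,k)|\le e^{-c\min(\sigma|k|^2,n)}$, and at $t=1$ the convergence is uniform in $k$. So $\mu(\cdot,D)$ tends to $t\mapsto G_{\sigma t}$ in $\X$. We conclude by choosing first $n$ and then $q$ large.\qed

\section{The ideal h-principle -- Proof of Proposition \ref{p:ideal}}\label{s:ideal}

\emph{Step 1. Approximable paths.} Let $R(t)$, $0\le t\le1$, be linear maps from the smooth fields in $H$ to $H^{-2}$. Put $[R]_K=\sup_t\|R(t)K\|_{0\to-2}$. We call $R$ \emph{approximable} if the conclusion of Proposition \ref{p:ideal} holds with $R$ in place of $\Phi$, for all $K$ and $\eta$. The ideal propagator of a smooth steady flow is approximable: switch the flow on and off near the endpoints. We use two closure properties.
\begin{enumerate}[(a)]
\item If the $R_m$ are approximable and $[R_m-R]_K\to0$ for every smoothing $K$, then $R$ is approximable. For multipliers, it suffices that the symbols are bounded by $C|k|$ and converge for each $k$, uniformly in $t$.
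\item If $R_1,R_2$ are approximable and $R_1(1)$ has finite order, then the path that runs first through $R_1(\cdot)$ and then through $R_2(\cdot)R_1(1)$ is approximable, for any division of $[0,1]$ into two intervals.
\end{enumerate}
Property (a) is immediate. For (b), write
\[
T_2(t)T_1(1)-R_2(t)R_1(1)=\big(T_2(t)-R_2(t)\big)R_1(1)+T_2(t)\big(T_1(1)-R_1(1)\big).
\]
First choose $T_2$ for the smoothing operator $R_1(1)K$. Then choose $T_1$ for $K$, using that $T_2$ is bounded on $H^{-2}$.

We call an operator $Z$ \emph{available} if $t\mapsto e^{ctZ}$ is approximable for every real $c$. For instance, $L_w=\curl(w\times\cdot\,)$ is available for every smooth steady velocity $w$.

\emph{Step 2. A nonlocal $\alpha$-effect.} For a unit vector $\nu$ and a bounded function $f$ with $f(-k)=\overline{f(k)}$, let $Z[\nu,f]$ be the multiplier with symbol
\[
f(k)\,(\ii k\times\nu)\otimes\nu .
\]
For $f=1$ this is the usual $\alpha$-effect $B\mapsto\curl((\nu\cdot B)\nu)$. We have $Z[\nu,f]Z[\nu,f']=0$, so $e^{tZ[\nu,f]}=I+tZ[\nu,f]$.

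Fix $n\in\Z^3\setminus\{0\}$, $\nu=n/|n|$, $\ell\in n^\perp$ and $c\in\R\setminus\{0\}$. For large $\lambda\in\N$, choose a smooth closed curve $\xi:\R/2\pi\Z\to n^\perp$ with $|\xi'|\le C\lambda^{1/2}$ that vanishes outside an interval of length $\lambda^{-1/2}$. It runs along a segment from $0$ to $\ell$, once around a circle through $\ell$, and back along the segment. The circle bounds a disc $\Omega$ of area $2\pi|c|/(\lambda|n|)$. Its orientation with respect to $\nu$ is the sign of $c$.

The steady shear $\xi(\lambda n\cdot x)$ has the ideal propagator
\[
T(t)B(x)=(I+\lambda t\,\xi'\otimes n)\,B(x-t\xi),\qquad\|T(t)\|\le C\lambda^{3/2},
\]
where $\xi$ and $\xi'$ are evaluated at $\lambda n\cdot x$. It couples $k$ only to $k+\lambda\Z n$. So, with $\Pi=\Pi_{<\lambda/2}$, the operator $\Pi T(t)\Pi$ is a multiplier. For $|k|<\lambda/2$ its symbol is
\[
\frac1{2\pi}\int_0^{2\pi}e^{-\ii tk\cdot\xi}\,d\theta\;I+\frac{\lambda t}{2\pi}\Big(\oint_\xi e^{-\ii tk\cdot y}\,dy\Big)\otimes n .
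\]
The first term tends to $I$. In the second, the two passages along the segment cancel, and Stokes' theorem turns it into
\[
c\,t^2\Big(\frac1{|\Omega|}\int_\Omega e^{-\ii tk\cdot y}\,dS\Big)(\ii k\times\nu)\otimes\nu .
\]
Moreover, $[T-\Pi T\Pi]_K\le C\lambda^{3/2}\lambda^{-2}\|K\|_{0\to2}\to0$. Letting $\lambda\to\infty$, we see that the path
\begin{equation}\label{e:loop}
t\mapsto I+Z[\nu,\,c\,t^2e^{-\ii tk\cdot\ell}]
\end{equation}
is approximable.

Now let $f(k)=\sum_jc_je^{-\ii k\cdot\ell_j}$ be a finite sum with $c_j\in\R$ and $\ell_j\in n^\perp$. Concatenate the paths \eqref{e:loop} for the pairs $(c_j/m,\ell_j)$, and repeat this $m$ times. The result is $I+Z[\nu,f_m(t,\cdot)]$ with $|f_m(t,k)-tf(k)|\le C/m$. Hence $Z[\nu,f]$ is available. By (a), the same holds for bounded pointwise limits of such $f$.

\emph{Step 3. Isolating one mode.} Fix $k_0\in\Z^3\setminus\{0\}$ and $z\in\C$. Average the function $2\operatorname{Re}(ze^{\ii k_0\cdot\ell})\,e^{-\ii k\cdot\ell}$ over $\ell$ in larger and larger discs of $n^\perp$. By Step 2, $Z[\nu,f]$ is available for the limit
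\[
f=z\,\mathbf 1_{k_0+\R n}+\bar z\,\mathbf 1_{-k_0+\R n}.
\]
Let $n$ run through primitive vectors with $|n|\to\infty$ whose directions tend to a given unit vector $\nu\perp k_0$. By (a), $Z[\nu,\,z\mathbf 1_{\{k_0\}}+\bar z\mathbf 1_{\{-k_0\}}]$ is available.

Take $\nu$ and then $\nu'=k_0\times\nu/|k_0|$. In the basis $(\nu,\nu')$ of $V_{k_0}$, we obtain all complex multiples of the two off-diagonal matrix units. These operators act by the conjugate matrices on $V_{-k_0}$, and by zero on all other modes.

\emph{Step 4. Lie brackets.} Let $\g$ be the set of available operators $Z$ such that $Z=\Pi_{<N}Z\Pi_{<N}$ for some $N$. Suppose that $Z$ is bounded on $H$, and that there are approximable paths $W_\delta$ with $W_\delta(1)$ of finite order and
\[
\sup_t\|W_\delta(t)-I\|_{0\to-2}\to0,\qquad\|W_\delta(1)-I-\delta Z\|=o(\delta)\qquad(\delta\to0).
\]
Concatenating $m$ copies of $W_{1/m}$ then shows that $t\mapsto e^{tZ}$ is approximable. We apply this to the paths that run through the factors of
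\[
e^{\delta Z_1}e^{\delta Z_2}\qquad\text{and}\qquad e^{\sqrt\delta L}e^{\sqrt\delta Z_1}e^{-\sqrt\delta L}e^{-\sqrt\delta Z_1}.
\]
Here $Z_1,Z_2\in\g$, and either $L\in\g$ or $L=L_w$ with $w$ a trigonometric polynomial. Since $Z_1$ involves only finitely many modes, $e^{sL}Z_1e^{-sL}=Z_1+s[L,Z_1]+O(s^2)$ in $\LL(H)$. It follows that $\g$ is a real Lie algebra and that $[L_w,\g]\subset\g$.

By Step 3, $\g$ contains each operator that acts as $A\in\mathfrak{sl}(V_k)$ on $V_k$ and as $\bar A$ on $V_{-k}$. Using $A$ and $\ii A$, we see that the complexification $\g_\C$ contains $\mathfrak{sl}(V_k)$ for every $k\ne0$.

Let $k$ and $l$ be linearly independent. Choose $c\perp l-k$ with $c\cdot l\neq0$, and put $w=ce^{\ii(l-k)\cdot x}$. Then $L_w$ maps $V_k$ to $V_l$, and it sends $b=k\times l$ to $\ii l\times(c\times b)=-\ii(c\cdot l)b\ne0$. For invertible $Z_k\in\mathfrak{sl}(V_k)$ and $Z_l\in\mathfrak{sl}(V_l)$,
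\[
[Z_l,[L_w,Z_k]]=Z_lL_wZ_k
\]
is therefore a nonzero element of $\g_\C\cap\Hom(V_k,V_l)$. Taking brackets shows that this intersection is stable under composition with $\mathfrak{sl}(V_l)$ on the left and with $\mathfrak{sl}(V_k)$ on the right. Products of traceless $2\times2$ matrices span all matrices, so the intersection is all of $\Hom(V_k,V_l)$.

For distinct parallel $k$ and $l$, we reach the same conclusion by taking a bracket through a third mode. Further brackets show that $\g$ contains every real traceless operator that involves only finitely many modes.

\emph{Step 5. Conclusion.} Write $\Pi=\Pi_{<N}$ and $X(t)=\Pi(\Phi(t)-I)\Pi$. By compactness,
\[
[I+X-\Phi]_K\le\|(I-\Pi)K\|+\|K\|\sup_t\|\Pi\Phi(t)\Pi-\Phi(t)\|_{0\to-2}\to0\qquad(N\to\infty).
\]
So it suffices to show that $I+X$ is approximable whenever $X$ is a continuous, piecewise linear path of operators on $\Pi H$ with $X(0)=0$.

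Let $J$ be an isometry from $\Pi H$ onto a space of trigonometric polynomials with frequencies $|k|\ge\Lambda>N$. Set
\[
Y(t)=(I-J)\,X(t)\,(\Pi+J^*).
\]
On $\Pi H$ we have $(\Pi+J^*)(I-J)=0$, so $Y(t)Y(t')=0$ for all $t,t'$. Hence $I+Y$ is a finite concatenation of paths $e^{tZ}$, where each $Z$ is an increment of $Y$. These increments are nilpotent, hence traceless, and so belong to $\g$. Thus $I+Y$ is approximable.

As $\Lambda\to\infty$, we have $\|J\|_{0\to-2}\to0$ and $\|J^*K\|\to0$. Therefore $[Y-X]_K\to0$, and $I+X$ is approximable by (a).\qed

\end{document}
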